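\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cred}{\operatorname{cr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\pd}{\mathrm{pd}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Thue--Morse and period-doubling spectra]{Non-autonomous Moran sets and the spectra of Thue--Morse and period-doubling Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

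\begin{document}

\begin{abstract}
We consider discrete Schr\"odinger operators whose potentials are generated by the Thue--Morse substitution, by its generalizations $0\mapsto 0^m1^m$, $1\mapsto 1^m0^m$, or by the period-doubling substitution. Their spectra are known to be Cantor sets of zero Lebesgue measure.

We prove that, at every non-zero coupling, each of these spectra has Hausdorff dimension one near each of its points. The proof builds a non-autonomous conformal Moran set inside the spectrum, in which long branching stages alternate with short stages consisting of a single map.

As a second application of the method, we show that the spectrum of the separable two-dimensional Thue--Morse Hamiltonian is the closure of its interior, however large the coupling.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Substitution sequences are the standard models of one-dimensional quasicrystals. We shall be concerned with the substitutions
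\[
 \zeta_m:\ 0\mapsto 0^m1^m,\ \ 1\mapsto 1^m0^m\quad(m\geq1)
 \qquad\text{and}\qquad
 \zeta_{\pd}:\ 0\mapsto 01,\ \ 1\mapsto 00 .
\]
Here $\zeta_1$ is the \emph{Thue--Morse} substitution and $\zeta_{\pd}$ is the \emph{period-doubling} substitution. We say that each $\zeta_m$ is \emph{of Thue--Morse type}.

Let $\zeta$ be one of these substitutions. Let $\Omega\subset\{0,1\}^{\Z}$ consist of those sequences all of whose finite subwords occur in some $\zeta^n(0)$. For $\omega\in\Omega$ and a real \emph{coupling constant} $\lambda\neq0$, define an operator on $\ell^2(\Z)$ by
\[
 (H_\omega u)(j)=u(j+1)+u(j-1)+\lambda\,\omega_j\,u(j).
\]
Since $\Omega$ is a minimal subshift, the spectrum $\Sigma=\Sigma(\zeta,\lambda)$ of $H_\omega$ does not depend on $\omega$. It is a Cantor set of zero Lebesgue measure \cite{bellissard,bbg,bovierghez,lenz}, so the natural measure of its size is its Hausdorff dimension $\HD(\Sigma)$.

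For the Fibonacci substitution, the corresponding dimension is well understood. It lies strictly between $0$ and $1$ at every non-zero coupling \cite{dgy}, and tends to zero as the coupling grows \cite{degt}. For the substitutions above, the results known to us are lower bounds, which we recall below. They do not determine the dimension for any $\lambda\neq0$.

\subsection*{Dimension of the spectrum}
Our main result determines the dimension in all cases. We write $|I|$ for the length of an interval $I$.

\begin{thm}[Full dimension]\label{thm:dimension}
Let $\zeta=\zeta_m$ for some $m\geq1$, or let $\zeta=\zeta_{\pd}$. Let $\lambda\neq0$, and let $U$ be an open interval that meets $\Sigma=\Sigma(\zeta,\lambda)$. Then
\[ \HD(\Sigma\cap U)=1. \]
More precisely, there are a probability measure $\mu$ on $\Sigma\cap U$ and a constant $C$ such that
\begin{equation}\label{eqn:gauge}
 \mu(I)\leq |I|\cdot\exp\Bigl(C\sqrt{\log(1/|I|)}\Bigr)
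\end{equation}
for all sufficiently short intervals $I$.
\end{thm}

In particular, the packing and box dimensions of $\Sigma$ also equal one.

\subsection*{Two-dimensional models}
The separable operator $H_1\otimes 1+1\otimes H_2$ on $\ell^2(\Z^2)$ has spectrum $\Sigma_1+\Sigma_2$, where $\Sigma_i$ is the spectrum of $H_i$. For two Fibonacci Hamiltonians at large coupling, this sum is again a Cantor set of measure zero, as follows from \cite{degt}. In the Thue--Morse case this never happens.

\begin{thm}[Sums and patterns]\label{thm:sums}
Let $\Sigma_1$ and $\Sigma_2$ be spectra of Thue--Morse type, with arbitrary non-zero coupling constants. Then the following hold.
\begin{enumerate}
 \item The set $\Sigma_1+\Sigma_2$ is the closure of its interior.
 \item If $U$ is an open interval meeting $\Sigma_1$ and $F\subset\R$ is finite, then $\Sigma_1\cap U$ contains a translate of $rF$ for every sufficiently small $r>0$.
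\end{enumerate}
\end{thm}

\subsection*{The method}
We adapt an idea of Rempe-Gillen and Urba\'nski \cite{ru}. In a non-autonomous conformal iterated function system, the contractions may change from one stage to the next. One may therefore insert stages that consist of a single map, chosen to enforce some desired property, and no dimension is lost if these stages are sufficiently sparse. In the appendix to \cite{ru}, the inserted maps serve to make orbits dense. Here they serve to keep energies in the spectrum.

The traces of the transfer matrices evolve under a polynomial map of $\C^2$. This map has an invariant line, corresponding to a constant potential, on which it acts as a Chebyshev polynomial. While the curve of traces stays close to the line, we can subdivide it almost as efficiently as an interval, but the curve may drift away in the process. A suitable single map brings it back. The key estimate is that a restoring stage of length $j$ pays for a branching stage of length comparable to $j^2$.

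Our contractions depend on the piece being subdivided as well as on the stage, so the theorems of \cite{ru} do not apply verbatim. We prove the required lower bound directly.

\subsection*{Previous and related results}
The Thue--Morse spectrum was studied, in part numerically, by Axel and Peyri\`ere \cite{axel}; see \cite{pef} for later computations for both classical substitutions. The work closest to ours is that of Liu and Qu \cite{liuqu}, who proved that
\[ \HD(\Sigma(\zeta_1,\lambda))\geq \frac{\log 2}{140\log 2.1} \]
for every coupling. Their argument rests on the observation that suitably rescaled trace polynomials converge to a cosine. Lemma~\ref{lem:blowup} is a version of that observation, with the rate that we need.

For $m\geq2$, Liu and Tang \cite{liutang} obtained lower bounds that are smaller than one and tend to one as $m\to\infty$. For period doubling, Liu, Qu and Yao \cite{lqy} proved the lower bound $\log\frac{1+\sqrt5}{2}/\log4$.

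The trace recursions of Section~\ref{sec:definitions} are classical, as are the arguments for Lemma~\ref{lem:spectrum}. The proof of Theorem~\ref{thm:sums} is modelled on the intersection property of Schmidt's games \cite{schmidt}.

\subsection*{Structure of the paper}
Section~\ref{sec:definitions} introduces the trace map and the \emph{windows} that form the pieces of our Moran sets. Section~\ref{sec:lower} contains the lower bound for such sets. The branching and restoring stages are constructed in Sections~\ref{sec:branching} and~\ref{sec:restoring}. We combine them in Section~\ref{sec:dimension} to prove Theorem~\ref{thm:dimension}, and in Section~\ref{sec:sums} to prove Theorem~\ref{thm:sums}.

\section{Definitions and First Estimates}\label{sec:definitions}

Fix $\zeta$ and $\lambda$. Let $L$ be the length of the word $\zeta(0)$, so that $L=2m$ for $\zeta_m$ and $L=2$ for $\zeta_{\pd}$. Put $\Lambda:=L^2$. The letters $C$ and $c$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $\zeta$. Define polynomials $P_k$ and $S_k$ by
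\[
 P_k(2\cos\theta)=2\cos k\theta,\qquad S_k(2\cos\theta)=\frac{\sin k\theta}{\sin\theta}.
\]

For a word $w=w_1\dots w_p$ and an energy $E\in\C$, the \emph{transfer matrix} is $G_w:=G_{w_p}\cdots G_{w_1}$, where
\[
 G_i:=\begin{pmatrix}E-\lambda i&-1\\1&0\end{pmatrix}\qquad(i=0,1).
\]
Set $A_n:=G_{\zeta^n(0)}$ and $B_n:=G_{\zeta^n(1)}$. We consider the real polynomials in $E$ given by
\[
 x_n:=\tr A_n,\qquad
 y_n:=\begin{cases}\tr(A_nB_n^{-1})-2&\text{if }\zeta=\zeta_m,\\
 \tr A_n-\tr B_n&\text{if }\zeta=\zeta_{\pd}.\end{cases}
\]

\begin{lem}[The trace map]\label{lem:tracemap}
For $n\geq1$ we have $(x_{n+1},y_{n+1})=T(x_n,y_n)$, where $T(x,y)=(x',y')$ is given for $\zeta_m$ by
\begin{equation}\label{eqn:tm}
 x'=P_{2m}(x)-S_m(x)^2y,\qquad y'=(2-x')\,S_m(x)^2y,
\end{equation}
and for $\zeta_{\pd}$ by
\begin{equation}\label{eqn:pd}
 x'=x^2-2-xy,\qquad y'=-xy .
\end{equation}
In the latter case the recursion also holds for $n=0$, and $y_0=\lambda$.
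\end{lem}

\begin{proof}
For $X,Y\in\SL_2(\C)$ we have
\[ \tr(XY)+\tr(XY^{-1})=\tr X\tr Y\quad\text{and}\quad \tr(XY^{-1})-2=-\det(X-Y). \]

Let $\zeta=\zeta_m$, and put $X:=A_n^m$ and $Y:=B_n^m$. Then $A_{n+1}=YX$ and $B_{n+1}=XY$. In particular $A_n$ and $B_n$ are conjugate for $n\geq1$, and so have the same trace. By the Cayley--Hamilton theorem, $X-Y=S_m(x_n)(A_n-B_n)$. Hence $\tr(XY^{-1})-2=S_m(x_n)^2y_n$. Since $\tr X=\tr Y=P_m(x_n)=:\xi$, we obtain
\[ x_{n+1}=\xi^2-2-S_m(x_n)^2y_n, \]
which is the first formula. The second follows from Fricke's identity for the trace of a commutator:
\[
 y_{n+1}=\tr(YXY^{-1}X^{-1})-2=2\xi^2+x_{n+1}^2-\xi^2x_{n+1}-4=(2-x_{n+1})(\xi^2-2-x_{n+1}).
\]

Let $\zeta=\zeta_{\pd}$. Then $A_{n+1}=B_nA_n$ and $B_{n+1}=A_n^2$, so $\tr(A_nB_n^{-1})$ is independent of $n$. It equals $2$ for $n=0$. Thus $x_{n+1}=x_n(x_n-y_n)-2$ and $\tr B_{n+1}=x_n^2-2$, as required.
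\end{proof}

In all cases $T(x,0)=(P_L(x),0)$. We also note that the first equation of \eqref{eqn:tm} can be written as
\begin{equation}\label{eqn:tmfactor}
 2-x'=S_m(x)^2\,(4-x^2+y).
\end{equation}

\begin{lem}[Traces and the spectrum]\label{lem:spectrum}
\leavevmode
\begin{enumerate}
 \item\label{item:inspectrum} If $E\in\R$ and $|x_n(E)|\leq2$ for infinitely many $n$, then $E\in\Sigma$.
 \item\label{item:zeros} If an open interval meets $\Sigma$, then it contains a simple zero of $x_n$ for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $E\in\R\setminus\Sigma$. By Johnson's theorem \cite{johnson,zhang}, the transfer matrix cocycle at $E$ is uniformly hyperbolic. In particular there are $C,c>0$, depending on $E$, such that for every $\omega\in\Omega$ there is a unit vector $e$ with $\|G_{\omega_1\dots\omega_p}e\|\leq C\exp(-cp)$ for all $p\geq1$.

The word $00$ occurs in $\zeta^3(0)$, so we may choose $\omega$ such that $\omega_1\omega_2\dots$ begins with $\zeta^n(0)\zeta^n(0)$. Since $e=x_nA_ne-A_n^2e$, we get
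\[ 1\leq(|x_n(E)|+1)\,C\exp(-cL^n). \]
Hence $|x_n(E)|\to\infty$, which proves (\ref{item:inspectrum}).

For (\ref{item:zeros}), let $p:=L^n\geq3$. Consider the periodic operator with potential $\lambda\zeta^n(0)$, acting on sequences with $u(j+p)=\sqrt{-1}\,u(j)$. This is a Hermitian $p\times p$ matrix. By Floquet theory \cite[Chapter~7]{teschl}, its eigenvalues are the zeros of $x_n$, and these zeros are simple.

Given $E\in\Sigma$ and $\eta>0$, there is a finitely supported unit vector $u$ with $\|(H_\omega-E)u\|<\eta$. Choose an integer interval that contains the support of $u$ and one further site on each side. The restriction of $\omega$ to this interval occurs in $\zeta^n(0)$ for all large $n$. Translating $u$ accordingly, we see that the above matrix has an eigenvalue within $\eta$ of $E$.
\end{proof}

\begin{lem}[The second coordinate at a zero]\label{lem:sign}
Suppose that $n\geq1$, $E\in\R$ and $x_n(E)=0$. Then $y_n(E)\geq0$ for $\zeta_m$, and $y_n(E)\neq0$ for $\zeta_{\pd}$.
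\end{lem}

\begin{proof}
In the first case, $B_n=GA_nG^{-1}$ for some $G\in\SL_2(\R)$. After a simultaneous conjugation, we may assume that $A_n$ is a rotation by $\pm\pi/2$. Then $A_nGA_n^{-1}$ is the transpose of $G^{-1}$. So $y_n+2=\tr(A_nGA_n^{-1}G^{-1})$ is the sum of the squares of the entries of $G^{-1}$, which is at least $2$.

In the second case, $y_n=\lambda\prod_{i<n}(-x_i)$. If $x_i(E)=0$ for some $i<n$, then the orbit continues with $(-2,0),(2,0),(2,0),\dots$, which contradicts $x_n(E)=0$.
\end{proof}

We now define the pieces of our construction and the maps between them. Let $\D$ be the unit disk. A holomorphic map is called \emph{real} if it commutes with complex conjugation.

\begin{defn}[Windows and transitions]\label{defn:windows}
A \emph{graph} is a bounded real holomorphic function $g$ on $\D$. We write $\|g\|$ for its supremum norm.

A \emph{window} of \emph{level} $n\geq1$ is a real holomorphic map $\psi:\D\to\C$ such that
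\[ \bigl(x_n(\psi(z)),y_n(\psi(z))\bigr)=(z,g_\psi(z))\qquad(z\in\D) \]
for some graph $g_\psi$. Its \emph{size} is $|\psi|:=|\psi'(0)|$, its \emph{defect} is $\|g_\psi\|$, and its \emph{core} is the interval $I(\psi):=\psi([-\frac12,\frac12])$.

A \emph{transition} of \emph{length} $k\geq1$ from a graph $g$ to a graph $\tilde g$ is a real holomorphic map $\phi:\D\to\frac12\D$ such that
\[ T^k\bigl(\phi(z),g(\phi(z))\bigr)=(z,\tilde g(z))\qquad(z\in\D). \]
\end{defn}

Windows and transitions have left inverses, and hence are univalent. Successive transitions compose to a transition. If $\psi$ is a window of level $n$ and $\phi$ is a transition of length $k$ from $g_\psi$ to $\tilde g$, then $\psi\circ\phi$ is a window of level $n+k$ with graph $\tilde g$, and $I(\psi\circ\phi)\subset I(\psi)$.

By Koebe's distortion theorem, every univalent $f$ on $\D$ satisfies
\begin{equation}\label{eqn:koebe}
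 \tfrac17|f'(0)|\leq|f'(z)|\leq12|f'(0)|\qquad(|z|\leq\tfrac12).
\end{equation}
Consequently
\begin{equation}\label{eqn:sizes}
 \tfrac17|\psi|\leq|I(\psi)|\leq12|\psi|
 \qquad\text{and}\qquad
 |(f\circ\phi)'(0)|\geq\tfrac17|f'(0)|\,|\phi'(0)|
\end{equation}
for every window $\psi$ and every transition $\phi$. By Lemma~\ref{lem:spectrum}, an energy that lies in cores of windows of arbitrarily high level belongs to $\Sigma$.

To construct transitions, we work on the larger disk $\Delta:=\frac32\D$, and use the function
\[ \theta(z):=\arccos(z/2)=\pi/2-\arcsin(z/2). \]
The Taylor coefficients of $\arcsin$ are non-negative, and $\theta'(z)=-(4-z^2)^{-1/2}$. Hence
\begin{equation}\label{eqn:theta}
 |\theta(z)-\pi/2|\leq\arcsin(3/4)<0.85\quad\text{and}\quad|\theta'(z)|\geq 2/5\qquad(z\in\Delta).
\end{equation}

\begin{lem}[Straightening]\label{lem:straighten}
Let $f:\Delta\to\C$ be real holomorphic, with $|f(z)-z|\leq1/10$ for all $z$. Then there is a real holomorphic map $\chi:\D\to\Delta$ with $f\circ\chi=\mathrm{id}$ and $|\chi'(0)|\geq9/10$.
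\end{lem}

\begin{proof}
By Rouch\'e's theorem, for $z\in\D$ the function $f-z$ has exactly one zero $\chi(z)$ in $\frac54\D$, and this zero is simple. So $\chi$ is real holomorphic. Since $|\chi(z)-z|\leq1/10$, Cauchy's estimate gives the bound on $\chi'(0)$.
\end{proof}

\section{A lower bound for systems of windows}\label{sec:lower}

As in \cite[Section~3]{ru}, we distribute mass over the pieces of each stage and estimate the result by a partition sum. Only the exponent one is needed, which makes the argument short.

\begin{lem}[Mass distribution]\label{lem:mass}
Let $N_n\geq1$ be integers and let $r_n>0$. Suppose that a window $\psi_\sigma$ is given for each word $\sigma\in\prod_{i=1}^n\{1,\dots,N_i\}$, $n\geq0$, where $\psi$ denotes the window of the empty word. Suppose that, whenever $\sigma$ has length $n-1$,
\[ \psi_{\sigma l}=\psi_\sigma\circ\phi_{\sigma,l}\qquad(1\leq l\leq N_n), \]
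where the $\phi_{\sigma,l}$ are transitions from $g_{\psi_\sigma}$ with pairwise disjoint images, and that $|\psi_{\sigma l}|\geq r_n|\psi_\sigma|$. Put
\[ \ell_n:=r_1\cdots r_n\,|\psi|\qquad\text{and}\qquad Z_n:=\prod_{i=1}^nN_ir_i . \]
Then there is a probability measure $\mu$ on $\Sigma\cap I(\psi)$ such that, for all $n$ and all intervals $I$ with $|I|\geq\ell_n$,
\[ \mu(I)\leq\frac{9\,|I|}{|\psi|\,Z_n}. \]
\end{lem}

\begin{proof}
The cores at stage $n$ are pairwise disjoint compact intervals, each contained in the core of its parent. Let $\mu$ be a weak limit of the uniform measures on the sets $\{\psi_\sigma(0):|\sigma|=n\}$. Then each core at stage $n$ has mass $(N_1\cdots N_n)^{-1}$. Every point in the support of $\mu$ lies in cores of arbitrarily high level, and hence in $\Sigma$.

By \eqref{eqn:sizes}, each core at stage $n$ has length at least $\ell_n/7$. So $I$ meets at most $7|I|/\ell_n+2\leq9|I|/\ell_n$ of them, and the claim follows.
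\end{proof}

\section{Branching stages}\label{sec:branching}

When a graph is small, the inverse branches of the Chebyshev map persist as transitions for a time proportional to $\log(1/\|g\|)$.

\begin{prop}[Branching]\label{prop:branching}
There is $M>1$ with the following property. Let $k\geq1$, let $g$ be a graph with $\|g\|\leq M^{-k}$, and let $I\subset[-\frac12,\frac12]$ be an interval of length $20L^{-k}$. Then there is a transition $\phi$ of length $k$, from $g$ to a graph $\tilde g$, whose image lies in the open disk with diameter $I$, and such that
\[ |\phi'(0)|\geq L^{-k}/2\qquad\text{and}\qquad\|\tilde g\|\leq M^k\|g\|. \]
If $\zeta=\zeta_{\pd}$, then moreover $\|\tilde g\|\leq2\|g\|$.
\end{prop}

\begin{proof}
Let $M_0\geq1$ be a Lipschitz constant for $T$ on $\{|x|\leq4,\ |y|\leq1\}$ in the maximum norm, and put $M:=10M_0$.

Let $I_0$ be the interval of length $14L^{-k}$ concentric with $I$. Its preimage in $[0,\pi]$ under $2\cos$ has length at least $7L^{-k}$. Hence this preimage contains $(2\pi l+\pi/2)/L^k$ for some integer $l$. For $z\in\Delta$, define
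\[ \tau(z):=\frac{2\pi l+\theta(z)}{L^k}\qquad\text{and}\qquad h(z):=2\cos\tau(z). \]
Then $h(0)\in I_0$, and by \eqref{eqn:theta},
\[ |h(z)-h(0)|\leq2\cosh(0.85)\cdot0.85\,L^{-k}<3L^{-k}. \]
So $h(\Delta)$ lies in the open disk with diameter $I$. In particular $|h|\leq1/2$, and thus $|\sin\tau|\geq\sqrt{15}/4$. Using \eqref{eqn:theta} again, we get $|h'|\geq\frac34L^{-k}$ on $\Delta$.

Fix $z\in\Delta$. For $0\leq i\leq k$ we have $T^i(h(z),0)=(\xi_i,0)$, where $\xi_i:=2\cos(L^i\tau(z))$. Note that $|\xi_i|\leq2\cosh(0.85)<3$ and $\xi_k=z$. Write $(X_i,Y_i):=T^i(h(z),g(h(z)))$. By induction on $i$,
\begin{equation}\label{eqn:shadow}
 \max\{|X_i-\xi_i|,|Y_i|\}\leq M_0^i\|g\|\leq10^{-k}\qquad(0\leq i\leq k).
\end{equation}
So Lemma~\ref{lem:straighten} applies to the function $z\mapsto X_k$, and provides a map $\chi$. The transition $\phi:=h\circ\chi$ leads to the graph $\tilde g:=Y_k\circ\chi$, and has the first set of properties.

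For period doubling, $|Y_k|=|g(h(z))|\prod_{i<k}|X_i|$. The unperturbed product telescopes:
\[
 \prod_{i<k}|\xi_i|=\frac{|\sin(2^k\tau)|}{|\sin\tau|}=\frac{|1-z^2/4|^{1/2}}{|\sin\tau|}\leq\frac{5}{\sqrt{15}}<1.3 .
\]
By \eqref{eqn:shadow}, the two products differ by at most $k4^{k-1}10^{-k}\leq0.1$. Hence $\|\tilde g\|\leq2\|g\|$.
\end{proof}

\section{Restoring stages}\label{sec:restoring}

We now construct a single transition that makes the defect much smaller. It follows an orbit that lingers near the fixed point $(2,0)$ of $T$. The gain from $j$ steps near this point is measured by
\[
 \delta_j:=\begin{cases}e^{-j^2/2}&\text{if }\zeta=\zeta_m,\\ 2^{-j}&\text{if }\zeta=\zeta_{\pd}.\end{cases}
\]

We use coordinates $(v,y)$ centered at the fixed point, where $v:=2-x+\beta y$. We put $\|p\|:=\max\{|v(p)|,|y(p)|\}$. Here we take $(\beta,\kappa):=(1/4,0)$ for $\zeta_m$, and $(\beta,\kappa):=(1/3,-2)$ for $\zeta_{\pd}$. By \eqref{eqn:tm}, \eqref{eqn:pd} and \eqref{eqn:tmfactor}, and since $S_m(2)=m$, we have
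\begin{equation}\label{eqn:local}
 v(Tp)=\Lambda v(p)+O(\|p\|^2),\qquad y(Tp)=y(p)\bigl(\kappa+O(\|p\|)\bigr)
\end{equation}
on bounded sets.

\begin{lem}[Blowing up the fixed point]\label{lem:blowup}
For $(w,t)\in\C^2$, let $p_j$ be the point with $v(p_j)=\Lambda^{-j}w$ and $y(p_j)=\Lambda^{-j}t$. Let $X_j(w,t)$ and $Y_j(w,t)$ be the $x$- and $y$-coordinates of $T^j(p_j)$. Then, for every $R>0$,
\[ X_j(w,t)\to2\cos\sqrt w\qquad\text{and}\qquad Y_j(w,t)=O(\delta_j) \]
as $j\to\infty$, uniformly for $|w|,|t|\leq R$.
\end{lem}

\begin{proof}
By \eqref{eqn:local} and $|\kappa|<\Lambda$, we have $\|Tp\|\leq\Lambda\|p\|(1+C\|p\|)$ when $\|p\|\leq1$. By induction, there is $r_0>0$ such that $\|T^ip\|\leq2\Lambda^i\|p\|$ whenever $\Lambda^i\|p\|\leq r_0$. Under the same condition, summing the errors in \eqref{eqn:local} gives
\begin{equation}\label{eqn:koenigs}
 |v(T^ip)-\Lambda^iv(p)|\leq C\sum_{l<i}\Lambda^{i-1-l}(\Lambda^l\|p\|)^2\leq C(\Lambda^i\|p\|)^2 .
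\end{equation}

In the rest of the proof, constants may depend on $R$. Choose $i_0$ with $R\Lambda^{-i_0}\leq r_0$. Then
\[ \|T^{j-i}p_j\|\leq C\Lambda^{-i}\qquad(0\leq i\leq j). \]
For $i\geq i_0$ this was just shown, and for $i<i_0$ it follows because $T$ maps bounded sets to bounded sets. So by \eqref{eqn:local},
\[ |Y_j|\leq R\Lambda^{-j}\prod_{i=1}^j\bigl(|\kappa|+C\Lambda^{-i}\bigr). \]
For period doubling this is $O(4^{-j}2^j)$. For $\zeta_m$ it is at most $C^j\Lambda^{-j^2/2}$, which is $O(e^{-j^2/2})$ since $\Lambda\geq4$. This proves the second claim.

Now fix a large $i\geq i_0$, and let $j\to\infty$. The $y$-coordinate of $T^{j-i}p_j$ is $Y_{j-i}(\Lambda^{-i}w,\Lambda^{-i}t)$, which tends to zero. By \eqref{eqn:koenigs}, its $v$-coordinate is $\Lambda^{-i}w+O(\Lambda^{-2i})$, uniformly in $j$. The entire function $s\mapsto2-2\cos\sqrt s$ is tangent to the identity at $0$. Hence we can write
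\[ 2-v(T^{j-i}p_j)=2\cos\bigl(L^{-i}\sqrt{w'}\bigr),\qquad\text{where } w'=w+O(\Lambda^{-i}). \]
Since $T^i$ is continuous and acts as $P_L^{\circ i}$ on $\{y=0\}$, it follows that $X_j=2\cos\sqrt{w'}+o(1)$. Therefore
\[ \limsup_{j\to\infty}\ \sup_{|w|,|t|\leq R}|X_j-2\cos\sqrt w|\leq C\Lambda^{-i}. \]
Letting $i\to\infty$ completes the proof.
\end{proof}

We shall apply this to curves through the fixed point. These may pass through it regularly, or with a fold, or nearly with a fold. The next definition covers all three cases.

\begin{defn}[Admissible curves]
Let $K\geq1$. A real holomorphic map $\gamma:\{|s|<1/K\}\to\C^2$ is \emph{$K$-admissible} if there are $a\in[-K,K]$ and $b\in[1/K,K]$ such that, with $\rho(s):=|a||s|+|s|^2$,
\[ |v(\gamma(s))-as-bs^2|\leq K|s|\,\rho(s)\qquad\text{and}\qquad|y(\gamma(s))|\leq K\rho(s). \]
\end{defn}

\begin{lem}[Graphs from admissible curves]\label{lem:zoom}
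For every $K$ there is $C=C(K,\zeta)$ with the following property. If $\gamma$ is $K$-admissible and $j\geq C$, then there are a graph $\tilde g$ and a real holomorphic map $\phi:\D\to\{|s|<1/K\}$ such that
\[ T^j(\gamma(\phi(z)))=(z,\tilde g(z))\qquad(z\in\D), \]
and such that
\[ \|\tilde g\|\leq C\delta_j,\qquad\sup|\phi|\leq CL^{-j},\qquad|\phi'(0)|\geq\Lambda^{-j}/C. \]
\end{lem}

\begin{proof}
Replacing $s$ by $-s$ if necessary, we may assume that $a\geq0$. For $z\in\Delta$ put $q(z):=\Lambda^{-j}\theta(z)^2$. By \eqref{eqn:theta} we have $|\theta|>0.7$ and $|\arg\theta|<\pi/4$. So $\Re q>0$, and also $|q|\leq6\Lambda^{-j}$. Using the principal square root, define
\[ s(z):=\frac{2q(z)}{a+\sqrt{a^2+4bq(z)}} . \]
This function is real holomorphic and satisfies $as+bs^2=q$. Its denominator has modulus at least $\max\{a,2\sqrt{b|q|}\}$. Hence $a|s|\leq2|q|$ and $b|s|^2\leq|q|$, so that
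\[ |s|\leq CL^{-j}\qquad\text{and}\qquad\rho(s)\leq C\Lambda^{-j}. \]
Furthermore $|s'|=|q'|/|a^2+4bq|^{1/2}\geq\Lambda^{-j}/C$, again by \eqref{eqn:theta}.

For large $j$, admissibility now gives
\[ \Lambda^jv(\gamma(s(z)))=\theta(z)^2+O(L^{-j})\qquad\text{and}\qquad\Lambda^jy(\gamma(s(z)))=O(1), \]
uniformly in $z$ and $\gamma$. By Lemma~\ref{lem:blowup}, the $x$-coordinate of $T^j(\gamma(s(z)))$ tends to $2\cos\theta(z)=z$, and its $y$-coordinate is $O(\delta_j)$, with the same uniformity. We obtain a map $\chi$ from Lemma~\ref{lem:straighten}, and set $\phi:=s\circ\chi$.
\end{proof}

Admissible curves are easy to find, because $T^2$ collapses the line $\{x=0\}$ to the fixed point.

\begin{lem}[Crossing the line $x=0$]\label{lem:crossing}
For a real holomorphic function $g$ defined near $0$, put $\gamma_g(s):=T^2(s,g(s))$.
\begin{enumerate}
 \item\label{item:uniform} There are $\eps_0\in(0,1)$ and $K$ such that $\gamma_g$ is $K$-admissible for every graph $g$ with $\|g\|\leq\eps_0$.
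 \item\label{item:germ} Suppose that $\zeta=\zeta_m$ and $g(0)\geq0$, or that $\zeta=\zeta_{\pd}$ and $g(0)\neq0$. Then $\gamma_g$ is $K$-admissible for some $K$ depending on $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $T(x,y)=(x',y')$ and $T^2(x,y)=(x'',y'')$, and put $v'':=2-x''+\beta y''$.

First let $\zeta=\zeta_m$. By \eqref{eqn:tm},
\[ 4-x'^2+y'=(2-x')\bigl(2+P_{2m}(x)\bigr)=(2-x')P_m(x)^2. \]
Applying \eqref{eqn:tmfactor} twice, and using $S_mP_m=S_{2m}$, we get
\[
 2-x''=S_m(x')^2\,S_{2m}(x)^2\,(4-x^2+y),\qquad y''=(2-x'')\,S_m(x')^2\,y' .
\]
The polynomial $S_{2m}$ has a simple zero at $0$. Hence $y''$ is divisible by $x^2$, and $v''=x^2F(x,y)$ for the polynomial
\[
 F(x,y):=S_m(x')^2\Bigl(\frac{S_{2m}(x)}{x}\Bigr)^2(4-x^2+y)\Bigl(1+\tfrac14S_m(x')^2y'\Bigr).
\]
At a point $(0,y)$ with $y\geq0$, we have $(x',y')=(2,0)$ if $m$ is even, and $(x',y')=(-2-y,(4+y)y)$ if $m$ is odd. All zeros of $S_m$ lie in $(-2,2)$, so $F(0,y)>0$ for $y\geq0$.

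Thus (\ref{item:germ}) holds with $a=0$ and $b=F(0,g(0))$. For (\ref{item:uniform}), choose $\eps_0$ such that $F(0,y)\geq F(0,0)/2$ for $y\in[-\eps_0,\eps_0]$, and take the same $a$ and $b$. Cauchy's estimates for $g$ show that $K$ can be chosen uniformly.

Now let $\zeta=\zeta_{\pd}$. A direct computation from \eqref{eqn:pd} gives
\[
 v''=4x^2-\tfrac83xy-x^2(x-y)\bigl(x-\tfrac13y\bigr),\qquad y''=xy\,\bigl(x(x-y)-2\bigr).
\]
Therefore $v(\gamma_g(s))=as+bs^2+O(|s|^3)$ and $y(\gamma_g(s))=O(|a||s|+|s|^2)$, where
\[ a=-\tfrac83g(0),\qquad b=4-\tfrac83g'(0)-\tfrac13g(0)^2 . \]
If $g$ is a graph with $\|g\|\leq\eps_0:=1/10$, then $b\in[3,5]$, and the implied constants are uniform for $|s|\leq1/2$. This proves (\ref{item:uniform}).

In case (\ref{item:germ}) we have $a\neq0$. Any error of order $|s|^2$ is then $O(|s|\rho(s))$, so the definition is satisfied with $1$ in place of $b$.
\end{proof}

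We obtain the two statements that will be used from now on.

\begin{prop}[Restoring]\label{prop:restoring}
There are $C_*\geq1$ and $j_*$ with the following property. If $\|g\|\leq\eps_0$ and $j\geq j_*$, then there is a transition $\phi$ of length $j+2$, from $g$ to a graph $\tilde g$, such that
\[ \|\tilde g\|\leq C_*\delta_j\qquad\text{and}\qquad|\phi'(0)|\geq\Lambda^{-j}/C_* . \]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:zoom} to $\gamma_g$, using Lemma~\ref{lem:crossing}~(\ref{item:uniform}). For large $j$, the image of $\phi$ lies in $\frac12\D$.
\end{proof}

\begin{prop}[Existence of windows]\label{prop:entry}
Let $U$ be an open interval that meets $\Sigma$. There is $C=C(U,\lambda,\zeta)$ such that, for every $j\geq C$, there is a window with core in $U$, size at least $\Lambda^{-j}/C$, and defect at most $C\delta_j$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:spectrum}, some $x_n$ with $n\geq1$ has a simple zero $E_0\in U$. Let $\eta$ be the local inverse of $x_n$ with $\eta(0)=E_0$, and put $g:=y_n\circ\eta$. By Lemmas~\ref{lem:sign} and~\ref{lem:crossing}~(\ref{item:germ}), the curve $\gamma_g$ is admissible. Let $\phi$ be given by Lemma~\ref{lem:zoom}. For large $j$, the map $\eta\circ\phi$ is a window of level $n+j+2$ with the stated properties.
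\end{proof}

\section{Full dimension of the spectrum}\label{sec:dimension}

We now combine the two kinds of stages. The gain of order $j^2$ has a different source in each of our two cases. For Thue--Morse type, the restoring stage is very effective. For period doubling it is less so, but the defect grows very slowly during branching.

\begin{prop}[One stage of the construction]\label{prop:stage}
There are $C,c>0$ such that, for every sufficiently large $j$, there is an integer $k=k(j)\geq cj^2$ with the following property. Every graph $g$ with $\|g\|\leq C_*\delta_j$ admits at least $e^{-Cj}L^k$ transitions $\phi$ with pairwise disjoint images, each of which satisfies
\[ |\phi'(0)|\geq e^{-Cj}L^{-k} \]
and leads to a graph of norm at most $C_*\delta_{2j}$.
\end{prop}

\begin{proof}
Suppose first that $\zeta=\zeta_m$, and put $k:=\lfloor j^2/(4\log M)\rfloor$. For large $j$,
\[ M^k\|g\|\leq C_*e^{-j^2/4}\leq\eps_0<1. \]
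Choose $\lfloor L^k/20\rfloor\geq L^k/40$ non-overlapping subintervals of $[-\frac12,\frac12]$ of length $20L^{-k}$, and apply Proposition~\ref{prop:branching} to each. We obtain transitions with disjoint images, leading to graphs of norm at most $\eps_0$.

Follow each of these by the transition of Proposition~\ref{prop:restoring}, with $2j$ in place of $j$. By \eqref{eqn:sizes}, the derivative of the composition at $0$ has modulus at least $L^{-k}\Lambda^{-2j}/(14C_*)$, as required.

Suppose now that $\zeta=\zeta_{\pd}$. Put
\[ k_1:=\Bigl\lfloor\frac{j}{2\log_2M}\Bigr\rfloor,\qquad n_1:=\lfloor j/3\rfloor,\qquad k:=k_1n_1 . \]
We perform $n_1$ rounds of branching, each of length $k_1$. In each round, we apply Proposition~\ref{prop:branching} as above to every graph produced by the previous round. The norms at most double in each round. So, for large $j$, they never exceed
\[ C_*2^{-j}2^{j/3}\leq2^{-j/2}\leq\min\{M^{-k_1},\eps_0\}, \]
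and the proposition applies throughout.

This yields at least $(2^{k_1}/40)^{n_1}$ transitions with disjoint images. By \eqref{eqn:sizes}, each has derivative of modulus at least $(2^{-k_1}/14)^{n_1}$ at $0$. As before, we finish by applying Proposition~\ref{prop:restoring} with $2j$ in place of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
By Proposition~\ref{prop:entry}, there is a window with core in $U$ and defect at most $\eps_0$. Fix a large integer $j_1$. By Proposition~\ref{prop:restoring}, there is then a window $\psi$ with core in $U$ and defect at most $C_*\delta_{j_1}$.

Put $j_n:=2^{n-1}j_1$ and $k_n:=k(j_n)$. At stage $n$, apply Proposition~\ref{prop:stage} with $j=j_n$ to every window of stage $n-1$. The new windows have defect at most $C_*\delta_{j_{n+1}}$, so the construction can be continued indefinitely. We obtain a system as in Lemma~\ref{lem:mass}, with
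\[ N_n=\lceil e^{-Cj_n}L^{k_n}\rceil\qquad\text{and}\qquad r_n=\tfrac17e^{-Cj_n}L^{-k_n}. \]
Let $\mu$ be the resulting measure on $\Sigma\cap U$. Since $j_1+\dots+j_n\leq2j_n$, there is a constant $C'$ with
\[ Z_n\geq\prod_{i=1}^n\tfrac17e^{-2Cj_i}\geq e^{-C'j_n}. \]

Let $I$ be a sufficiently short interval, and let $n\geq2$ be minimal with $\ell_n\leq|I|$. Then
\[ |I|<\ell_{n-1}\leq|\psi|\,L^{-k_{n-1}}\leq|\psi|\,L^{-cj_n^2/4}. \]
Hence $j_n\leq C''\sqrt{\log(1/|I|)}$ for a constant $C''$ independent of $I$. Lemma~\ref{lem:mass} gives $\mu(I)\leq9|I|e^{C'j_n}/|\psi|$, and \eqref{eqn:gauge} follows.

In particular, for every $t<1$ we have $\mu(I)\leq|I|^t$ for all sufficiently short $I$. By the mass distribution principle \cite[Section~4.1]{falconer}, $\HD(\Sigma\cap U)=1$.
\end{proof}

\begin{remark}
We do not claim that the correction factor in \eqref{eqn:gauge} is optimal. It cannot be replaced by a constant, since $\Sigma$ has measure zero.
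\end{remark}

\section{Intersections and sums}\label{sec:sums}

In this section, all substitutions are of Thue--Morse type. Restoring one spectrum then gains an amount of order $j^2$, and costs any other spectrum only an amount of order $j$. Hence several spectra can be restored in turn.

To keep track of these amounts, put $\alpha:=\log M/\log L$, and define the \emph{credit} of a non-degenerate compact interval $I$ by
\[
 \cred(I):=\sup\Bigl\{\log\frac1{\|g_\psi\|}-\alpha\log\frac{12|\psi|}{|I|}\ :\ \psi\text{ is a window with }I\subset I(\psi)\Bigr\}.
\]
The supremum of the empty set is $-\infty$. By definition,
\begin{equation}\label{eqn:credit}
 \cred(I')\geq\cred(I)-\alpha\log(|I|/|I'|)\qquad\text{whenever } I'\subset I.
\end{equation}

\begin{lem}[Renewing the credit]\label{lem:credit}
There is $C\geq\alpha$ with the following property. If $\cred(I)>C$ and $j\geq C$, then $I$ contains the core $I'$ of a window of level greater than $j$, such that
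\[ |I'|\geq e^{-Cj}|I|\qquad\text{and}\qquad\cred(I')\geq j^2/2-C . \]
\end{lem}

\begin{proof}
Take $C\geq\max\{j_*,\ \alpha\log(20L)+\log(1/\eps_0)\}$. By assumption, there is a window $\psi$ with $I\subset I(\psi)$ and
\[ \|g_\psi\|\leq\eps_0\Bigl(\frac{t}{20L}\Bigr)^\alpha,\qquad\text{where } t:=\frac{|I|}{12|\psi|}\leq1 . \]
By \eqref{eqn:koebe}, the interval $\psi^{-1}(I)\subset[-\frac12,\frac12]$ has length at least $t$. Let $k$ be minimal with $20L^{-k}\leq t$. Then $L^k\leq20L/t$, and hence
\[ M^k\|g_\psi\|=L^{k\alpha}\|g_\psi\|\leq\eps_0. \]

Apply Proposition~\ref{prop:branching} to a subinterval of $\psi^{-1}(I)$, and then apply Proposition~\ref{prop:restoring}. We obtain a window of level greater than $j$, whose core $I'$ lies in $I$ and whose defect is at most $C_*e^{-j^2/2}$. By \eqref{eqn:sizes}, its size is at least
\[ \frac{|\psi|\,L^{-k}\Lambda^{-j}}{98\,C_*}\geq c\,\Lambda^{-j}|I|. \]
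By \eqref{eqn:sizes} again, $|I'|\geq c\Lambda^{-j}|I|/7$ and $\cred(I')\geq j^2/2-\log C_*-\alpha\log84$. The claim follows on increasing $C$.
\end{proof}

\begin{prop}[Stable intersections]\label{prop:intersections}
Let $\Sigma_1,\dots,\Sigma_J$ be spectra of Thue--Morse type, and let $U_i$ be an open interval meeting $\Sigma_i$ for each $i$. Then there are $\ell>0$ and compact intervals $I_i\subset U_i$, with $|I_i|\geq2\ell$, that have the following property. If $f_1,\dots,f_J$ are isometries of $\R$ such that $\bigcap_if_i(I_i)$ has length at least $\ell$, then
\[ \bigcap_{i=1}^Jf_i(\Sigma_i\cap I_i)\neq\emptyset. \]
If $\Sigma_i$ and $U_i$ do not depend on $i$, then the intervals $I_i$ may be taken to be equal.
\end{prop}

\begin{proof}
We may assume that the $U_i$ are bounded. Write $\cred_i$ for the credit associated with $\Sigma_i$. Let $C$ be a constant for which Lemma~\ref{lem:credit} holds for all $J$ spectra. Choose an integer $j_1\geq C$ such that
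\begin{equation}\label{eqn:j1}
 (j-J)^2/2-C-JC^2j>C\qquad\text{for all } j\geq j_1,
\end{equation}
and put $N:=C+JC^2(j_1+J)+1$.

Apply Proposition~\ref{prop:entry} to each $\Sigma_i$ with the same large parameter $j'$, and let $I_i$ be the resulting cores. We make the same choice for all $i$ if the data do not depend on $i$. There is a constant $C'$, independent of $j'$, such that $|I_i|\geq2\ell$ for $\ell:=e^{-C'j'}$.

The corresponding windows have size at most $7|U_i|$ and defect $O(e^{-j'^2/2})$. So every subinterval of $I_i$ of length $\ell$ has credit at least $j'^2/2-O(j')$. We fix $j'$ so large that this credit is at least $N$.

Given the isometries $f_i$, let $K_{j_1}\subset\bigcap_if_i(I_i)$ be a compact interval of length $\ell$. We construct intervals $K_{j_1}\supset K_{j_1+1}\supset\cdots$ as follows. At step $j\geq j_1$, take the index $i\equiv j\pmod J$, and apply Lemma~\ref{lem:credit} to $f_i^{-1}(K_j)$, for the spectrum $\Sigma_i$ and with parameter $j$. This gives an interval $I'$, and we put $K_{j+1}:=f_i(I')$.

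We must check that $\cred_i(f_i^{-1}(K_j))>C$. By \eqref{eqn:credit}, an earlier step $l$ lowers each credit by at most $C^2l$. If $j<j_1+J$, the credit in question is therefore at least $N-JC^2(j_1+J)>C$. Otherwise it was renewed at step $j-J$, and it is at least the left-hand side of \eqref{eqn:j1}. So the construction never stops.

Let $E\in\bigcap_jK_j$. For each $i$, the point $f_i^{-1}(E)\in I_i$ lies in cores of windows for $\Sigma_i$ of arbitrarily high level. Hence it belongs to $\Sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Let $E_1\in\Sigma_1$ and $E_2\in\Sigma_2$, and let $U_1$ and $U_2$ be small open intervals around these points. Apply Proposition~\ref{prop:intersections} with $f_1(E)=E$ and $f_2(E)=t-E$. If $t$ is within $\ell$ of the sum of the midpoints of $I_1$ and $I_2$, then $I_1\cap(t-I_2)$ has length at least $\ell$. Hence
\[ t\in(\Sigma_1\cap U_1)+(\Sigma_2\cap U_2). \]
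So $\Sigma_1+\Sigma_2$ contains intervals arbitrarily close to $E_1+E_2$. As the sum is compact, this proves the first claim.

For the second, write $F=\{p_1,\dots,p_J\}$. Apply the proposition to $J$ copies of $\Sigma_1$ and $U$, with all $I_i$ equal, and with $f_i(E)=E-rp_i$. If $r\operatorname{diam}F\leq\ell$, then the hypothesis on $\bigcap_if_i(I_i)$ is satisfied. We obtain $E$ with $E+rp_i\in\Sigma_1\cap U$ for all $i$.
\end{proof}

\begin{remark}
For period doubling, the gain in Proposition~\ref{prop:restoring} is only exponential in $j$, and the analogue of \eqref{eqn:j1} fails. We do not know whether the sum of two period-doubling spectra always contains an interval.
\end{remark}

\end{document}
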